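# Spin gap or Néel instability: phase diagram of the spin-1/2 depleted Heisenberg model for CaV₄O₉

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin-1/2 Heisenberg antiferromagnet on the 1/5-depleted square lattice has a spin gap if and only if its staggered susceptibility is finite. The gapless couplings form a nonempty compact set between the dimer and plaquette limits. On this set a staggered field $h$ induces a moment of at least $ch\ln(1/h)$, and an arbitrarily weak, unfrustrated, rotation invariant extra exchange produces Néel long range order. The results rest on a new correlation inequality for the loops of the Quantum Monte Carlo representation. Long range order of the unperturbed model is not proved.

PACS numbers: 75.10.Jm, 75.30.Kz, 75.50.Ee

Whether Néel long range order (LRO) withstands the removal of sites from a planar antiferromagnet became a concrete question when a spin gap was observed in CaV₄O₉ [1]. Simulations address it by monitoring the spin gap and the staggered response, and they find that the response diverges where the gap disappears. Nothing obvious forces this. A state of free Dirac spinons is gapless, yet its Néel correlations decay like $r^{-4}$ and its staggered susceptibility is finite.

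For classical ferromagnets such behavior is excluded by Simon's inequality [2]. A version for the quantum XY model was found recently, but its proof does not reach the Heisenberg point [3]. Lee–Yang methods give a gap in a staggered field, with a bound that vanishes with the field [4].

The lattice of CaV₄O₉ consists of four-spin plaquettes with bonds $J_0$, joined by dimer bonds $J_1$. We put $J_0=\lambda$ and $J_1=1-\lambda$, and study
$$H=\sum_{\langle xy\rangle}J_{xy}\,\mathbf S_x\cdot\mathbf S_y$$
on a torus of $L\times L$ plaquettes, with $L$ even and $N=4L^2$ spins. All sites are equivalent. The sublattice sign is $\eta_x=\pm1$. The ground state is a unique singlet [5].

Troyer, Kontani and Ueda [6] found by Quantum Monte Carlo (QMC) that a Néel phase lies between gapped dimer and plaquette phases. Its boundaries were later placed at $J_0/J_1=0.603520(10)$ and $1.064382(13)$ [7]. Rigorous knowledge is much smaller. Perturbation theory gives a gap near the decoupled limits [8]. Infrared bounds [9] have established spin-1/2 order on the square lattice only recently, with computer assistance [10], and the depleted lattice is more weakly ordered.

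Here we prove the link between the two diagnostics at every coupling. Let $\Delta$ be the gap to the lowest state of nonzero spin, and let $M=\sum_x\eta_xS^z_x$. Let $f(\lambda,h)$ be the free energy per site of $H-hM$ at temperature $T=1/\beta$, and let $\chi_s=-\partial_h^2f|_{h=0}$. Write $e(\lambda,h)$ for the ground state energy per site at $L=\infty$, and $m(h)=-\partial_he$ for either one-sided derivative. Positive constants $c,C$ never depend on $\lambda$, $L$ or $T$. The usual norm, entropy and boundary estimates give, for $0\le h\le1$,
$$|f(\lambda',h)-e(\lambda,h)|\le C\,(|\lambda-\lambda'|+T+1/L).\tag{1}$$

**Theorem 1.** (a) At $T=0$, for all $\lambda$ and $L$,
$$e^{-C(1+\chi_s)}\le\Delta\le C\chi_s^{-1/2}.$$
Moreover there are a nonempty compact set $\mathcal N\subset(0,1)$ and a constant $h_0>0$ with the following properties.

(b) For $\lambda\notin\mathcal N$, the gap is bounded below and the ground state spin correlations decay exponentially, uniformly for large $L$.

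(c) For $\lambda\in\mathcal N$, we have $\Delta\to0$ as $L\to\infty$, and $m(h)\ge ch\ln(1/h)$ for $0<h\le h_0$.

(d) For all $\lambda$, $T$ and $L$,
$$\chi_s\ge c\ln\frac1{\operatorname{dist}(\lambda,\mathcal N)+T+1/L}-C .$$

The gapless couplings are also arbitrarily close to true order. Let $\mathbf n_i=\sum_{x\in i}\eta_x\mathbf S_x$ be the Néel vector of plaquette $i$, and set
$$H_g=H-\frac g2\sum_{i,j}K(i-j)\,\mathbf n_i\cdot\mathbf n_j,\qquad \hat K(k)=\frac1{1+\rho^2\omega_k},$$
where $\omega_k=4-2\cos k_1-2\cos k_2$. The kernel $K$ is positive, sums to one and decays exponentially on the scale $\rho$. The added exchange is unfrustrated, and its total strength per spin is at most $4g$.

**Theorem 2.** For every $\lambda_*\in\mathcal N$ and $0<g\le1$ there are a finite $\rho$ and an open interval around $\lambda_*$ on which the ground state of $H_g$ has LRO. That is, $m_s^2=N^{-2}\langle(\sum_i\mathbf n_i)^2\rangle$ stays bounded away from zero as $L\to\infty$.

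To obtain these results we use the loop representation [11], with $0<\lambda<1$ and $\beta\ge2$. Up to a constant, $e^{-\beta H}$ is the limit as $\varepsilon\to0$ of a product of $\beta/\varepsilon$ layers. Each layer contains, in a fixed order, one factor $1+a(\frac12-2\mathbf S_x\cdot\mathbf S_y)$ per bond, with $a=\varepsilon J_{xy}/2$. We take $1/\varepsilon\ge2$ to be an integer.

Call these factors *vertices*, and the pieces of world line between them *edges*. Direct the world lines forward in time on one sublattice and backward on the other. A vertex then has two incoming and two outgoing edges, and two possible states. It is *idle*, with weight 1, if each incoming edge continues on its own site. It is a *bar*, with weight $a$, if the two continuations are exchanged.

The probability of a configuration is proportional to the product of these weights, times 2 for each loop. Changing one vertex changes the number of loops by one. Hence, given all other vertices, a vertex is a bar with probability at most $2a\le\varepsilon$.

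Let $G(p,q)$ be the probability that the space-time points $p,q$ lie on the same loop. As $\varepsilon\to0$ it converges uniformly to $4\eta_x\eta_y\langle S^z_x(\tau)S^z_y(\tau')\rangle$.

The algebraic input is the theory of stable polynomials, which have no zero when all variables have positive imaginary part [12]. Stability is preserved by derivatives in nonnegative directions and by setting a variable to zero, unless the result vanishes identically.

Consider a network in which some vertices may be fixed or removed, and which is cut at finitely many points. Give each start of an open strand a variable $x_i$, and each end a variable $y_j$. Define
$$\Phi=\sum_{\text{configurations}}(\text{vertex weights})\;2^{\#\text{closed loops}}\prod_{\text{strands }i\to j}(x_i+y_j).$$

**Lemma 1.** Suppose that differentiating $\Phi$ and setting variables to zero leaves $Q=\sum_{1\le i<j\le4}c_{ij}z_iz_j$. Then the numbers $\sqrt{c_{12}c_{34}}$, $\sqrt{c_{13}c_{24}}$, $\sqrt{c_{14}c_{23}}$ satisfy the triangle inequalities.

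*Proof.* A bare edge has the stable polynomial $x+y$. A single vertex has
$$(x_1+y_1)(x_2+y_2)+a(x_1+y_2)(x_2+y_1).$$
At a zero of this polynomial in the upper half plane, the cross ratio of $x_1,x_2,-y_1,-y_2$ would be negative. The $x$'s and the $-y$'s would then alternate on a circle. This is impossible, because the real axis separates them.

Joining an end $y$ to a start $x$ amounts to applying $\partial_x+\partial_y$ and setting $x=y=0$. Indeed, this turns $(x_i+y)(x+y_j)$ into $x_i+y_j$, and $x+y$ into 2. Thus $\Phi$ is stable, and $Q$ is stable or zero.

A real stable multiaffine polynomial obeys the Rayleigh inequality $\partial_1Q\,\partial_2Q\ge Q\,\partial_1\partial_2Q$ at all real points [12]. Here it reads
$$(c_{13}z_3+c_{14}z_4)(c_{23}z_3+c_{24}z_4)\ge c_{12}c_{34}z_3z_4 .$$
The discriminant condition for this quadratic form is the claim. ∎

Fix two points $p,q$. For a set $\mathcal U$ of further points, let $E(\mathcal U)$ be the event that, after cutting at $\mathcal U$, the points $p$ and $q$ lie on two different open strands.

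**Lemma 2.** $\;\mathbb P(E(\{u,u'\}))\le32\,[G(p,u)G(u',q)+G(p,u')G(u,q)]$.

*Proof.* Cutting at all four points gives $\Phi=\sum_\sigma c_\sigma\prod_i(x_i+y_{\sigma(i)})$, a sum over permutations. The term $\sigma$ contributes $2^{\#\text{cycles}}c_\sigma$ to the partition function $Z$. Differentiate in $x_p$ and $x_q$, and set $y_u=y_{u'}=0$.

The coefficient of $x_ux_{u'}$ is $\sum c_\sigma\ge Z/16$. The coefficient of $y_py_q$ collects the $\sigma$ that map $\{u,u'\}$ onto $\{p,q\}$. These make up the event $E$ and have at most two cycles, so this coefficient is at least $Z\,\mathbb P(E)/4$. The coefficient of $x_uy_p$ requires $\sigma(u')=p$, so it is at most $ZG(p,u')/2$. The other three mixed coefficients are bounded in the same way. Lemma 1 gives the result. ∎

For a vertex $v$, let $E_v$ be the event $E(\mathcal U)$ with cuts at the heads of its two incoming edges. It does not depend on the state of $v$. The next lemma is the central step. It bounds the influence of $v$ on the connection of $p$ to $q$ by the probability of $E_v$.

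**Lemma 3.** Fix some vertices so that a known path leads from $p$ to an incoming edge $t$ of an unfixed vertex $v$. In this conditional measure let $\theta$ be the probability of $E_v$. Let $\mu_0$ and $\mu_1$ be the probabilities that $q$ lies on the loop of $p$, given that $v$ is idle and a bar respectively. Then
$$(\mu_1-\mu_0)^2\le C\theta\,(\mu_0+\mu_1).\tag{2}$$

*Proof.* Remove $v$. Two open strands remain. Their ends are $t$ and the other incoming edge $t'$, with variables $y,y'$. Their starts have variables $x,x'$, labeled so that an idle vertex joins $y$ to $x$.

A configuration has type A if the strand from $x$ ends at $y$, and type B otherwise. Add the index 0, 1 or 2 according to whether $q$ lies on a closed loop, on the strand ending at $t$, or on the strand ending at $t'$. Index 2 is the event $E_v$. Cut at $q$, and let $A_i,B_i$ be the total weights of the six classes. Then
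$$\begin{aligned}\Phi={}&[A_0(x+y)(x'+y')+B_0(x+y')(x'+y)](x_q+y_q)\\&+[A_1(x+y_q)(x'+y')+B_1(x'+y_q)(x+y')](x_q+y)\\&+[A_2(x'+y_q)(x+y)+B_2(x+y_q)(x'+y)](x_q+y').\end{aligned}$$
Define
$$U_A=A_0+A_2,\quad U_B=B_0+B_2,\quad V_A=A_1+B_2,\quad V_B=B_1+A_2,$$
and put $U=U_A+U_B$, $V=V_A+V_B$ and $\Pi=A_2+B_2$. Differentiating in $y_q$ and setting $y=0$ leaves
$$(U-\Pi)xx'+(V-\Pi)x_qy'+U_Axy'+V_Ax'x_q+U_Bx'y'+V_Bxx_q .$$
By Lemma 1,
$$\sqrt{(U-\Pi)(V-\Pi)}\le\sqrt{U_AV_A}+\sqrt{U_BV_B}.$$
The square of the right side equals $UV-(\sqrt{U_AV_B}-\sqrt{U_BV_A})^2$. Also $\sqrt{U_AV_B}+\sqrt{U_BV_A}\le\sqrt{UV}$. Therefore
$$|U_AV_B-U_BV_A|\le\sqrt{\Pi(U+V)\,UV}.\tag{3}$$

Now restore $v$. An idle vertex closes two loops in type A and one in type B, while a bar does the opposite. Thus $\mu_i=Y_i/(Y_i+F_i)$, where
$$Y_0=2(2V_A+V_B-\Pi),\qquad F_0=4(2U_A+U_B-\Pi),$$
and $Y_1,F_1$ follow by exchanging A and B. Multiplying out gives
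$$Y_0F_1-Y_1F_0=24(V_AU_B-V_BU_A)-8\Pi(V_A-V_B-U_A+U_B).$$
Put $\Omega=2(A_0+B_0)+A_1+B_1+\Pi$. Then $U,V\le\Omega$, $\Pi\le V$ and $2\Omega\le Y_i+F_i\le4\Omega$. With (3) we obtain
$$|\mu_1-\mu_0|\le13\sqrt{\Pi V}/\Omega.$$
Finally $\mu_0+\mu_1\ge V/2\Omega$ and $\theta\ge\Pi/2\Omega$, which proves (2). ∎

We can now derive the correlation inequality. Let $d(p,q)$ be the larger of the graph distance and the time distance, and let $B_r(p)$ be the corresponding ball. In the limit $\varepsilon\to0$, define the truncated susceptibility
$$X_r=\sum_y\int d\tau\;G(p,(y,\tau))\,1\{(y,\tau)\in B_r(p)\}\le4\chi_s .$$
It does not depend on $p$.

**Proposition.** For integers $r\ge4$ and $d(p,q)>r$,
$$G(p,q)\,\ln\frac{cr}{X_r}\le C(1+X_r)\sup_{u\in B_r(p)}G(u,q).\tag{4}$$

*Proof.* We reveal the loop of $p$ step by step and measure the information gained. This idea is borrowed from percolation theory [13]. Work at small $\varepsilon$, and put $R=r-3$. Write $G^*$ for the supremum in (4), and $X$ for $\varepsilon$ times the sum of $G(p,u)$ over the edges $u$ in $B_r(p)$. Then $X\to3X_r$ as $\varepsilon\to0$.

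Follow the loop from $p$, revealing each new vertex on arrival. Stop when the loop closes or leaves $B_R(p)$, and let $\pi$ be the probability that it leaves. In that case it meets at least $R/\varepsilon$ edges or $R$ bars in $B_{R+1}(p)$.

Whether the loop reaches a vertex does not depend on the state of that vertex. So the probability that it meets a bar with incoming edges $u,u'$ is at most $\varepsilon[G(p,u)+G(p,u')]$. Markov's inequality gives
$$\pi\le CX/R.\tag{5}$$

Let $\mu$ be the conditional probability that $q$ lies on the loop. It is a martingale, it starts at $G=G(p,q)$, and it ends at zero if the loop closes first. Let $D_k$ be the conditional mean increase of $\mu\ln\mu$ at step $k$. Jensen's inequality gives
$$\sum_k\mathbb E D_k\ge G\ln(1/\pi).\tag{6}$$

Consider one step, at a vertex $v$, in the notation of Lemma 3. Let $P\le2a\le\frac12$ be the probability of a bar, so that $\mu=(1-P)\mu_0+P\mu_1$. If $\mu=0$ then $D=0$. Otherwise $D=(1-P)\psi(\mu_0)+P\psi(\mu_1)$, where
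$$\psi(z)=z\ln\frac z\mu-z+\mu\le C\,\frac{(z-\mu)^2}{z+\mu}\Big(1+\ln^+\frac z\mu\Big).$$
For the first term use $|\mu_0-\mu|=P|\mu_1-\mu_0|$, $\mu_0+\mu\ge P(\mu_0+\mu_1)$ and $\mu_0\le2\mu$. For the second use $|\mu_1-\mu|\le|\mu_1-\mu_0|$ and $\mu_1+\mu\ge(\mu_0+\mu_1)/2$. By (2) we also have $\mu_1\le C(\mu+\theta)$. Applying (2) to both terms yields
$$D\le Ca\theta\,[1+\ln^+(\theta/\mu)].\tag{7}$$

The logarithm in (7) requires a lower bound on $\mu$. Let $v=v_1,v_2,\dots$ be the successive vertices of the same bond, in the time direction in which the path is moving. Let $n\le1/\varepsilon$ be the largest integer such that, after $v_1$ and up to and including $v_n$, neither world line of the bond meets a bar or the point $p$. It does not depend on the state of $v$.

Suppose that $E_v$ holds and $v$ is idle. Either $q$ is already on the loop of $p$, or the two world lines belong to the two distinct loops of $p$ and $q$. In the second case none of $v_1,\dots,v_n$ has been revealed. Turning any one of them into a bar merges the two loops and multiplies the weight by $a/2$. The original configuration can be recovered, since the new bar is the first one on these world lines from $v$ onward.

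We have $an\le\frac12$, and $v$ is idle with probability at least $\frac12$ given the other vertices. With $\mathbb E'$ the current conditional expectation, the two cases therefore give
$$\mu\ge\tfrac a8\,\mathbb E'[n\,1_{E_v}].$$
Insert this in (7) and apply Jensen's inequality given $E_v$. Since $J\ln(16/J)$ is bounded for $J\le1$,
$$D\le Ca\,\mathbb E'\Big[1_{E_v}\ln\frac8{an}\Big]\le C\varepsilon\,\mathbb E'\Big[1_{E_v}\Big(1+\ln\frac1{\varepsilon n}\Big)\Big].\tag{8}$$

If $\varepsilon n<1$, then a bar $v'\ne v$ or the point $p$ lies on one of the two world lines within $n$ layers of $v$. For a vertex or point $o$ on these world lines with $|\tau_o-\tau_v|\le1$, put
$$\kappa(o,v)=-\ln\max(\varepsilon,|\tau_o-\tau_v|),$$
and put $\kappa=0$ otherwise. The sum of $\varepsilon\kappa$ over either argument, taken over vertices, is at most $C$. Each vertex is revealed at most once, so (8) gives
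$$\sum_k\mathbb ED_k\le C\varepsilon\sum_v\Big\{[1+\kappa(p,v)]\,\mathbb P(E_v)+\sum_{v'\ne v}\kappa(v',v)\,\mathbb P(E_v,\ v'\text{ is a bar})\Big\},\tag{9}$$
where $v$ runs over the vertices that can be reached before stopping. All edges involved lie in $B_r(p)$.

There are three sums in (9).

- By Lemma 2, $\varepsilon\sum_v\mathbb P(E_v)\le CXG^*$.
- On $E_v$ the loop of $q$ passes through $v$, so $\mathbb P(E_v)\le2G^*$. The terms with $\kappa(p,v)$ thus contribute at most $CG^*$.
- Let $\mathcal U$ consist of the heads of the four edges entering $v$ and $v'$. The event $E(\mathcal U)$ contains $E_v$ and does not depend on the state of $v'$. Hence $\mathbb P(E_v,\ v'\text{ is a bar})\le\varepsilon\,\mathbb P(E(\mathcal U))$. Taking the ends of the two strands shows that $E(\mathcal U)$ implies $E(\{u,u'\})$ for some pair in $\mathcal U$. Lemma 2 then bounds the last sum by $CXG^*$.

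Combining these bounds with (5) and (6), and letting $\varepsilon\to0$, proves (4). ∎

We first apply (4) to the spin gap. There are constants $c_0,r_0$ such that, if $X_r\le c_0\ln r$ for one integer $r\ge r_0$, then (4) gives $G(p,q)\le\frac12G^*$. Iterating,
$$X_r\le c_0\ln r\quad\Longrightarrow\quad G(p,q)\le2^{\,1-d(p,q)/r}.\tag{10}$$

By the Marshall sign rule [5], $S_x^+|0\rangle$ overlaps the lowest state with $S^z=1$. So if the condition in (10) holds as $T\to0$, then $\Delta\ge(\ln2)/r$. Since $X_r\le4\chi_s$, we may choose $r$ of order $e^{C(1+\chi_s)}$. This gives the lower bound in Theorem 1(a). At $\lambda=0,1$ the gap equals 1.

The upper bound is the single mode estimate. The vector $M|0\rangle$ is a triplet, so
$$\chi_s=\frac2N\sum_{n>0}\frac{|\langle n|M|0\rangle|^2}{E_n-E_0}\le\frac{\langle[M,[H,M]]\rangle}{N\Delta^2}\le\frac C{\Delta^2}.$$

Next we turn to the staggered magnetization. In a field, a loop of total vertical length $\Lambda$ has weight $2\cosh(h\Lambda/2)$ in place of 2 [11]. Apply Jensen's inequality to the ratio of partition functions, and use $\ln\cosh z\ge0.4\min(z^2,z)$. With $\Lambda$ now the length of the loop through $p$, we get
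$$f(\lambda,0)-f(\lambda,h)\ge\mathbb E\,\frac{\ln\cosh(h\Lambda/2)}{\Lambda}\ge\frac{h^2}{10}\,\mathbb E\min(\Lambda,2/h)\ge\frac{h^2}{10}X_r .\tag{11}$$
Here $r=\lfloor ch^{-1/3}\rfloor$ is chosen so that the total length of the world lines in $B_r$ is at most $2/h$.

Choose $h_0<1$ so that $r\ge r_0$ and $\ln r\ge\frac14\ln(1/h)$ for $h\le h_0$. With $c_1=c_0/40$, define
$$\mathcal N=\{\lambda\in[0,1]:\ e(\lambda,0)-e(\lambda,h)\ge c_1h^2\ln(1/h)\ \text{ for all }0<h\le h_0\}.$$
This set is closed. It excludes $\lambda=0,1$, where the energy shift is $O(h^2)$.

If $\lambda\notin\mathcal N$, the defining inequality fails strictly at some $h$. By (1) and (11), the condition in (10) then holds for all nearby couplings, large $L$ and small $T$. This proves Theorem 1(b), locally uniformly in $\lambda$.

For $\lambda\in\mathcal N$, concavity of $e$ gives $m(h)\ge c_1h\ln(1/h)$.

To prove (d) we use the Lee–Yang theorem [14]. It states that the partition function has only imaginary zeros in $h$, and it applies after rotating one sublattice by $\pi$. The product formula over these zeros gives
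$$f(\lambda,0)-f(\lambda,h)\le\chi_sh^2/2.$$
Take $h^2=\operatorname{dist}(\lambda,\mathcal N)+T+1/L$. If $h\le h_0$, then (d) follows from (1) and the definition of $\mathcal N$. Otherwise it is trivial for large $C$. Together with (a), it shows that $\Delta\to0$ on $\mathcal N$.

It remains to show that $\mathcal N$ is not empty. We use the known idea that rotation symmetry can distinguish valence bond states through half-integer spins at corners or disclinations [15]. Suppose that $\mathcal N$ is empty. By compactness, $\Delta\ge\Delta_0>0$ for all $\lambda\in[0,1]$ and all large $L$.

We first show that bond energies see this gap. For a bond $xy$ with $\eta_x=1$, put
$$b=-\tfrac43\mathbf S_x\cdot\mathbf S_y,\qquad I=-S_x^+S_y^-,\qquad O=P_x^\uparrow P_y^\downarrow,$$
where $P^{\uparrow},P^{\downarrow}$ are spin projectors. Cut both world lines at the times $0$ and $\tau$. The coefficients of $\Phi/Z$ are then spin correlations. At a cut $i$, the monomials $x_i$, $y_i$, $x_iy_i$ and $1$ insert, respectively, the projector on the Néel direction, the opposite projector, $\eta S^+$ and $\eta S^-$.

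At both times, differentiate in the start variable on site $x$ and set the end variable on site $y$ to zero. The two remaining variables at each time insert $I$ or $O$ when exactly one of them is present. Otherwise they insert an operator that changes $S^z$, whose ground state correlation is at most $e^{-\Delta_0\tau}$. Lemma 1, in the limits $\varepsilon\to0$ and $T\to0$, gives
$$|\langle I(\tau)I\rangle\langle O(\tau)O\rangle-\langle I(\tau)O\rangle\langle O(\tau)I\rangle|\le2e^{-\Delta_0\tau}.$$
The scalar parts of $I$ and $O$ are $b/2$ and $(1+b)/4$. Their other parts create states of nonzero spin and contribute at most $Ce^{-\Delta_0\tau}$. Substituting,
$$\langle b(\tau)b\rangle-\langle b\rangle^2\le Ce^{-\Delta_0\tau}.$$
Hence $\partial_\lambda H$ connects the ground state only to itself and to levels at least $\Delta_0$ above it.

This suffices for quasi-adiabatic continuation [16]. Choose a real odd function $W$, decaying faster than any power, with $\int W(t)e^{i\omega t}dt=i/\omega$ for $|\omega|\ge\Delta_0$. Solve
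$$\partial_\lambda\mathcal V_\lambda=i\int dt\,W(t)\,e^{itH}(\partial_\lambda H)e^{-itH}\;\mathcal V_\lambda,\qquad\mathcal V_0=1 .$$
By first order perturbation theory, $\mathcal V=\mathcal V_1$ maps the dimer product state exactly to the plaquette product state.

The same formula defines a rotation invariant unitary on any graph with the two bond types. We use its standard locality property, which needs no gap [16]. On graphs of bounded degree and uniformly quadratic volume growth, let $\mathcal O$ be supported on a set $\Gamma$. Then $\mathcal V^\dagger\mathcal O\mathcal V$ differs from the same expression built on the $r$-neighborhood of $\Gamma$ by at most $C_k|\Gamma|r^{-k}\|\mathcal O\|$, for every $k$. Here $C_k$ may depend on $\Delta_0$.

Now tile the surface of a cube with squares, $\ell$ along each side. Replace each edge of the tiling by a dimer bond, and each node by a ring of plaquette bonds. The resulting graph is locally the depleted lattice, except at the eight corners, where the rings are triangles. Apply $\mathcal V$ to its dimer product state. The result $\Psi$ is a singlet.

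Compare a square ring at distance $r$ from the corners with a plaquette of a large torus. By locality, it fails to be in the plaquette ground state with probability $O(r^{-k})$. Choose $r_1$, independent of $\ell$, so that these probabilities sum to at most $0.01$ over the rings beyond $r_1$.

Let $\Gamma_1$ consist of the rings within $r_1$ of one corner, and $\Gamma_2$ of those within $r_1$ of the other seven. Put $\mathcal R_j=\exp(i\pi S^z_{\Gamma_j})$. The state $\Psi$ is a singlet, and with probability at least $0.99$ so are all the remaining rings. Hence $|\langle\mathcal R_1\mathcal R_2\rangle|\ge0.98$.

But $\Gamma_1$ contains an odd number of spins, so rotation invariance gives $\langle\mathcal R_1\rangle=0$. By locality, $\langle\mathcal R_1\mathcal R_2\rangle-\langle\mathcal R_1\rangle\langle\mathcal R_2\rangle\to0$ as $\ell\to\infty$. This contradiction completes the proof of Theorem 1. ∎

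The divergent response can be converted into LRO by the infrared method for spread-out interactions [17]. Let $\lambda_*\in\mathcal N$, and choose $h\le h_0$ with $gc_1\ln(1/h)\ge2$. By (1) and concavity, for $\lambda$ near $\lambda_*$ and large $L$, a ground state of $H-hM$ has moment $m=\langle M\rangle/N\ge h/g$.

Use it as a trial state for $H_g$, and let $e_0$ be the ground state energy per site of $H$. Since $\hat K\ge0$ and $\hat K(0)=1$, the trial energy per site is at most
$$e_0+hm-2gm^2\le e_0-h^2/g.$$
In the ground state of $H_g$, the added exchange must supply at least this gain. With $\mathbf n_k=L^{-1}\sum_je^{ik\cdot j}\mathbf n_j$ and $S(k)=\langle\mathbf n_{-k}\cdot\mathbf n_k\rangle$, we therefore have
$$2gm_s^2+\frac g{2N}\sum_{k\ne0}\hat K(k)S(k)\ge\frac{h^2}g.\tag{12}$$

Draw the lattice as squares and octagons. The mirror lines between rows or columns of plaquettes cut only dimer bonds and added bonds, and they exchange the sublattices. Rotate one sublattice by $\pi$ about the $y$ axis. Reflection combined with complex conjugation then maps $\eta_x\mathbf S_x$ to the same operator on the mirror site. The lattice Yukawa kernel $K$ is reflection positive [17], and hence so is $H_g$.

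Gaussian domination [9,17], with the shifts applied only in the $K$ term, bounds the susceptibility of $n^z_k$ by $1/[g(1-\hat K(k))]$ for $k\ne0$. The double commutator of $n^z_k$ with $H_g$ is at most $C$. The Cauchy–Schwarz inequality in the spectral representation then gives
$$S(k)\le C\,[g(1-\hat K(k))]^{-1/2}.$$
Now $\hat K/\sqrt{1-\hat K}\le1/(\rho\sqrt{\omega_k})$, which is integrable in two dimensions. Thus (12) becomes
$$2gm_s^2\ge h^2/g-C\sqrt g/\rho .$$
The right side is positive for large $\rho$, which proves Theorem 2. ∎

Comparing with earlier work, the QMC data [6,7] indicate that $\mathcal N$ is the interval $0.6035\lesssim J_0/J_1\lesssim1.0644$, with LRO in its interior. Our results do not locate $\mathcal N$. They do not show that it is an interval, that it contains the isotropic point, or that $H$ itself has LRO. The logarithmic divergence is also weaker than the power law expected at the two boundaries.

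What we establish goes beyond the simulations in being exact and valid at every coupling. The decoupled limits cannot be joined within the gapped region, and the gap closes only where the Néel susceptibility diverges. To our knowledge, inequality (4) and the resulting bound $\Delta\ge e^{-C(1+\chi_s)}$ are new for the quantum Heisenberg model. Their proofs use only that the lattice is connected, bipartite, of bounded degree, and has equivalent sites.

For the unfrustrated model of CaV₄O₉ we conclude that depletion leaves exactly two possibilities. Either there is a spin gap, or an arbitrarily weak unfrustrated exchange orders the system. A gapless spin liquid with finite staggered susceptibility cannot occur at any ratio $J_0/J_1$.

**References**

[1] S. Taniguchi *et al.*, J. Phys. Soc. Jpn. **64**, 2758 (1995).

[2] B. Simon, Commun. Math. Phys. **77**, 111 (1980); E. H. Lieb, *ibid.* 127; M. Aizenman and B. Simon, *ibid.* 137.

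[3] *Geometric correlation inequalities for the quantum XY and dimer models*, arXiv:2612.37706.

[4] C. Rayudu and J. Takahashi, arXiv:2607.10765; S. Bravyi, D. Gosset, Y. Liu and B. Wong, arXiv:2607.14401.

[5] E. Lieb and D. Mattis, J. Math. Phys. **3**, 749 (1962).

[6] M. Troyer, H. Kontani and K. Ueda, Phys. Rev. Lett. **76**, 3822 (1996).

[7] L. Zhang and F. Wang, Phys. Rev. Lett. **118**, 087201 (2017). For the critical exponents see M. Troyer, M. Imada and K. Ueda, J. Phys. Soc. Jpn. **66**, 2957 (1997).

[8] D. A. Yarotsky, J. Stat. Phys. **118**, 119 (2005). For recent finite size gap criteria see T. Grover, arXiv:2611.07400.

[9] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978); T. Kennedy, E. H. Lieb and B. S. Shastry, *ibid.* **53**, 1019 (1988).

[10] N. Chadha, T. Wang, P. A. Nosov, M. G. Scheer and E. Khalaf, arXiv:2611.03241.

[11] H. G. Evertz, G. Lana and M. Marcu, Phys. Rev. Lett. **70**, 875 (1993); M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994); D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

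[12] P. Brändén, Adv. Math. **216**, 302 (2007); J. Borcea, P. Brändén and T. M. Liggett, J. Amer. Math. Soc. **22**, 521 (2009). The stability of $\Phi$ is a form of the quantum Lee–Yang property [4,14], and is closely related to D. Ruelle's Grace-like polynomials.

[13] G. R. Grimmett and M. S. T. Piza, Commun. Math. Phys. **189**, 465 (1997); V. Dewan and S. Muirhead, Probab. Theory Relat. Fields **185**, 41 (2023). Those arguments rely on monotonicity or independence. Lemmas 2 and 3 take their place here.

[14] T. Asano, J. Phys. Soc. Jpn. **29**, 350 (1970); M. Suzuki and M. E. Fisher, J. Math. Phys. **12**, 235 (1971). The quadratic bound is due to C. M. Newman, Commun. Math. Phys. **41**, 1 (1975).

[15] Y. You, T. Devakul, F. J. Burnell and T. Neupert, arXiv:1807.09788; O. Dubinkin and T. L. Hughes, arXiv:1807.09781; A. Rasmussen and Y.-M. Lu, arXiv:1809.07325. The two singlet phases of this lattice are distinguished by their edge states in [7].

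[16] M. B. Hastings and X.-G. Wen, Phys. Rev. B **72**, 045141 (2005); S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, Commun. Math. Phys. **309**, 835 (2012); B. Nachtergaele, R. Sims and A. Young, J. Math. Phys. **60**, 061101 (2019).

[17] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978); M. Biskup, L. Chayes and N. Crawford, J. Stat. Phys. **122**, 1139 (2006).
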